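\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30mm, bottom=30mm, left=27mm, right=27mm]{geometry}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\title{The largest hypergraphs without tight cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_r(n)$ be the largest number of edges in an $r$-uniform hypergraph on $n$ vertices with no tight cycle. For fixed $r\geq 3$, a construction of B.~Janzer gives $f_r(n)=\Omega(n^{r-1}\log n/\log\log n)$, while the best known upper bound, due to Letzter, is $O(n^{r-1}(\log n)^5)$. In this paper we determine the order of magnitude for $r=3$, showing that $f_3(n)=\Theta(n^2\log n/\log\log n)$. We also prove that $f_r(n)=O(n^{r-1}\log n\log\log n)$ for every fixed $r\geq 3$, so that $f_r(n)=n^{r-1}(\log n)^{1+o(1)}$.
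\end{abstract}

\section{Introduction}

The largest graphs without cycles are the trees, and counting their edges is an easy exercise. For hypergraphs the difficulty of the corresponding problem depends on which notion of cycle is used. It is well understood for Berge cycles and loose cycles (see the discussion in \cite{Letzter}), but for tight cycles the order of magnitude of the answer has not been known in any uniformity above two.

A \emph{tight cycle} in an $r$-uniform hypergraph is a cyclic sequence of more than $r$ distinct vertices in which any $r$ consecutive vertices form an edge. Write $f_r(n)$ for the largest number of edges in an $n$-vertex $r$-uniform hypergraph with no tight cycle. S\'os and, independently, Verstra\"ete (see \cite{Verstraete}) asked whether $f_r(n)=\binom{n-1}{r-1}$, the value attained by a star. Huang and Ma \cite{HuangMa} showed that for $r\geq3$ the star can be beaten by a constant factor, and B.~Janzer \cite{Janzer} proved that
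\begin{equation}\label{eq_lower}
f_r(n)=\Omega(n^{r-1}\log n/\log\log n)\qquad\text{for each fixed }r\geq 3.
\end{equation}
In the other direction, Sudakov and Tomon \cite{SudakovTomon} obtained the bound $n^{r-1}e^{O(\sqrt{\log n})}$, which Letzter \cite{Letzter} improved to $O(n^{r-1}(\log n)^5)$. Our main result strengthens \eqref{eq_lower} to a two-sided estimate when $r=3$. In particular, the factor $\log\log n$ in \eqref{eq_lower} cannot be removed.

\begin{theorem}\label{thm_three}
We have $f_3(n)=\Theta(n^2\log n/\log\log n)$.
\end{theorem}

Part of the proof works in every uniformity, and determines the correct power of the logarithm.

\begin{theorem}\label{thm_general}
For each fixed $r\geq 3$ we have $f_r(n)=O(n^{r-1}\log n\log\log n)$. In particular, $f_r(n)=n^{r-1}(\log n)^{1+o(1)}$.
\end{theorem}

The lower bounds in both theorems are given by \eqref{eq_lower}; our contribution is the upper bounds. Like Sudakov and Tomon \cite{SudakovTomon} and Letzter \cite{Letzter}, we pass to a sublinear expander, a method that goes back to Koml\'os and Szemer\'edi \cite{KS}. Our way of closing a cycle is adapted from the work of Alon, Buci\'c, Sauermann, Zakharov and Zamir \cite{ABSZZ} on rainbow cycles. They split the colours at random and show that each half reaches most of the expander, observing that every boundary edge of the reachable set makes some colour pivotal. For Theorem~\ref{thm_three} we need a new dichotomy. Either the hypergraph looks locally like Janzer's construction, and a breadth-first search finds a short tight cycle, or the expansion argument can be improved by a power of $\log n$.\medskip

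For $r\geq 4$ our bound and \eqref{eq_lower} still differ by a factor of $(\log\log n)^2$, and we have not been able to answer the following.

\begin{question}
Is $f_r(n)=\Theta(n^{r-1}\log n/\log\log n)$ for each fixed $r\geq 4$?
\end{question}

In place of the breadth-first search, our approach would need short tight cycles in sparse $(r-1)$-uniform hypergraphs. This is closely related to Conlon's question (see \cite{MPS}) of whether forbidding one tight cycle of length $k$, with $r\mid k$, forces at most $O(n^{r-1+c(r)/k})$ edges.

\section{Proofs of our results}

Throughout, $r\geq 3$ is fixed, $n$ is sufficiently large, logarithms are natural, and implicit constants depend only on $r$. We put
\[
\Lambda=r\log n,\qquad \delta=\frac{1}{10\log\Lambda},\qquad d=\left\lceil\frac{10^{10}\log n}{\log\log n}\right\rceil.
\]
The parameter $d$ is used only for $r=3$, where $\Lambda=O(d\log d)$ and $1/\delta=O(\log d)$.

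Let $V=V_1\cup\dots\cup V_r$ be a partition of a set of $n$ vertices, with indices taken modulo $r$. A \emph{system} is a non-empty set $H$ of edges, each with one vertex in every class, together with, for each $i$, a partition of $H$ into \emph{$i$-lines}, such that the edges of an $i$-line agree outside $V_i$. (Lines are the blocks of \cite{SudakovTomon}, except that we allow a block to be split into several lines.) We call $i$ the \emph{direction} of an $i$-line, and regard lines of different directions as different. The $i$-line containing an edge $q$ is denoted by $\ell_i(q)$. For an $i$-line $\ell$, let $V(\ell)$ be the $(r-1)$-set that its edges share outside $V_i$, and let $L(\ell)=\{v\in V_i: V(\ell)\cup\{v\}\in\ell\}$. Any non-empty subset of $H$, with the induced partitions, is a \emph{subsystem}.

Suppose that $r=3$. We say that $v\in V_i$ is \emph{popular} at a line $\ell'$ of direction other than $i$ if $v\in L(\ell_i(q))$ for at least $d^{0.9}$ edges $q\in\ell'$. Given an $i$-line $\ell$ and $v\in L(\ell)$, the edge $V(\ell)\cup\{v\}$ is an \emph{$i$-hub} if there are at least $d/24$ edges $q\in\ell$ such that $v$ is popular at both lines through $q$ other than $\ell$. A \emph{hub} is an $i$-hub for some $i$. Note that passing to a subsystem cannot create a hub.

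The factor $\log n/\log\log n$ comes from our first lemma.

\begin{lemma}\label{lemma_hubs}
Let $r=3$, and let $H$ be a system in which every line has between $d$ and $2d$ edges. If at least half of the edges are hubs, then $H$ contains a tight cycle.
\end{lemma}

\begin{proof}
Write $X,Y,Z$ for $V_1,V_2,V_3$. We may assume that at least $|H|/6$ edges are $3$-hubs. For $q\in H$, let $P(q)$ be the set of $v\in L(\ell_3(q))$ which are popular at both $\ell_1(q)$ and $\ell_2(q)$. Then $\sum_q|P(q)|\geq |H|d/144$. By convexity, there are at least $|H|(d/144-3)^3$ tuples $(x,y,z,z',a,b)$ such that $q=xyz\in H$ and $z',a,b$ are distinct elements of $P(q)\setminus\{z\}$. For some partition $Z=Z_0\cup Z_1$, at least a quarter of them have $z\in Z_0$ and $z'\in Z_1$. We keep only these, so we have at least $\gamma|H|d^3$ tuples, where $\gamma=10^{-8}$.

An \emph{$x$-class} is a maximal set of tuples agreeing in all coordinates except $x$, and similarly for $y$, $z$ and $z'$. There are at most $|H|/d$ lines in each direction, and at most $(2d)^2/d^{0.9}=4d^{1.1}$ vertices of $Z$ are popular at any given $1$-line or $2$-line. So there are at most $64|H|d^{2.3}$ classes for each of $x$ and $y$, and at most $8|H|d^2$ for each of $z$ and $z'$. Repeatedly delete any $x$- or $y$-class with at most $\sqrt d+1$ remaining tuples, and any $z$- or $z'$-class with at most $\gamma d/20$ remaining tuples. This removes at most $(4/5+o(1))\gamma|H|d^3$ tuples, so some tuple survives. Fix its last two coordinates $a,b$, and call $\{x,y,z,z'\}$ \emph{good} if $(x,y,z,z',a,b)$ survives. In a good set, $z,z',a,b$ are distinct and each forms an edge with $xy$. Moreover, with $t=\lceil 3\log n/\log\log n\rceil$, we can exchange either of $x,y$ for another vertex in more than $\sqrt d$ ways, and either of $z,z'$ in more than $t+1$ ways, keeping the set good.

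We now grow a rooted tree of walks on $X\cup Y$. Fix a good set $\{w_0,w_1,c_0,c_1\}$ with $w_0\in X$, $w_1\in Y$, $c_0\in Z_0$ and $c_1\in Z_1$. The root is the walk $w_0$, and its only child is $w_0w_1$. A node at depth $j\geq1$ will be a walk $w_0\dots w_j$ together with distinct vertices $c_0,\dots,c_j$, where $c_i\in Z_{i\bmod 2}$, such that $\{w_{j-1},w_j,c_{j-1},c_j\}$ is good. If $j\leq t$, we first exchange $c_{j-1}$ in this set for a vertex $c_{j+1}\notin\{c_0,\dots,c_j\}$. We then create one child for each way of exchanging $w_{j-1}$ in the new set for a vertex $w_{j+1}\neq w_{j-1}$. Writing $e_i=w_{i-1}w_i$, the construction ensures that
\begin{equation}\label{eq_window}
\text{if $e_{i-1},e_i,e_{i+1}$ lie on a walk in the tree, then each of them forms an edge with $c_i$.}
\end{equation}

The tree has at least $d^{t/2}>n$ nodes, so two of its walks end at the same vertex. Choose two such nodes at minimal distance in the tree. By minimality, the last vertices of the nodes on the tree path between them form a cycle $x_1y_1\dots x_ky_k$. Here $k\geq2$, because the walks do not backtrack and siblings end at different vertices. The cycle consists of one branch traversed away from the root and one branch traversed towards it (either may be empty), and these meet in at most two \emph{junctions}.

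For each $j$ we choose $z_j$ forming an edge with each of $x_jy_j$, $y_jx_{j+1}$ and $x_{j+1}y_{j+1}$, with indices modulo $k$. At most two of the disjoint pairs $y_jx_{j+1}$ contain a junction, and for these we use $a$ and $b$. For any other $j$ the three pairs are consecutive on one branch, say $y_jx_{j+1}=e_i$, and by \eqref{eq_window} we may take $z_j$ to be the vertex $c_i$ of that branch. Since $w_i\in X$ exactly when $i$ is even, the index $i$ is even on the branch traversed away from the root, and odd on the other. So the two branches use vertices of $Z_0$ and $Z_1$ respectively, and the $z_j$ are distinct. Thus $x_1y_1z_1\dots x_ky_kz_k$ is a tight cycle.
\end{proof}

We now turn to expanders, for general $r$. Let $\cL$ be the set of lines of a system, and let $N=|\cL|$. For $A\subseteq\cL$, let $\partial A$ be the set of edges which lie both on a line in $A$ and on a line outside $A$. The system is a \emph{$\rho$-expander} if $N\leq e^\Lambda$, every line has at least $\rho$ edges, and
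\begin{equation}\label{eq_expansion}
|\partial A|\geq\frac{\rho}{2\Lambda}\,|A|\log\frac{N}{|A|}\qquad\text{for all non-empty }A\subseteq\cL.
\end{equation}
The next lemma follows from a standard maximisation argument, as in \cite{ABSZZ,SudakovTomon}.

\begin{lemma}\label{lemma_expander}
A system with at most $e^\Lambda$ lines, and with at least $2\rho$ times as many edges as lines, has a subsystem which is a $\rho$-expander.
\end{lemma}

\begin{proof}
Choose a subsystem $H$, with $N$ lines, maximising $|H|/(N(\Lambda+\log N))$. Comparison with the whole system gives $\rho':=|H|/N\geq\rho$. For a non-empty set $A$ of lines of $H$, let $e(A)$ be the number of edges all of whose lines are in $A$, and let $e(\emptyset)=0$. By maximality,
\[
e(A)\leq\rho'|A|\,\frac{\Lambda+\log|A|}{\Lambda+\log N}\leq\rho'|A|.
\]
Now \eqref{eq_expansion} follows from $|\partial A|=\rho'N-e(A)-e(\cL\setminus A)$. Also, each line $\ell$ has $\rho'N-e(\cL\setminus\{\ell\})\geq\rho'$ edges.
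\end{proof}

Most of the remaining work goes into the following statement.

\begin{lemma}\label{lemma_cycle}
There is a constant $C_r$ such that a $\rho$-expander contains a tight cycle if either
\begin{enumerate}[(i)]
\item $\rho=C_r\Lambda\log\Lambda$; or
\item $r=3$, $\rho=d/12$, every line has at most $2d$ edges, and there are no hubs.
\end{enumerate}
\end{lemma}

Fix an expander $H$ satisfying (i) or (ii). Implicit constants below do not depend on $C_r$.

Consider a sequence of lines starting at $\ell$ and ending at $g$, in which the direction increases by one at each step and consecutive lines share an edge. If $\ell$ is an $i$-line, list $V(\ell)$ in the order of the classes $V_{i+1},\dots,V_{i+r-1}$, and at each step, from $\ell_j(q)$ to $\ell_{j+1}(q)$ say, append the vertex of $q$ in $V_j$. If the listed vertices are distinct, we call the sequence a \emph{path} from $\ell$ to $g$. Its vertices then form a tight path which begins with $V(\ell)$ and ends with $V(g)$. Paths with no steps are allowed.

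For $U\subseteq V$, write $\ell\to_U g$ if there is a path from $\ell$ to $g$ whose vertices outside $V(\ell)$ all lie in $U$. If $q=\{v_1,\dots,v_r\}$ is an edge with $v_i\in V_i$, then putting $v_{i+1}$ in front of a path shows that
\begin{equation}\label{eq_prepend}
\text{if }\ \ell_{i+1}(q)\to_U g\ \text{ and }\ v_{i+1}\notin U,\ \text{ then }\ \ell_i(q)\to_{U\cup\{v_i\}}g.
\end{equation}
Let $B_g(U)=\{\ell:\ell\to_{U\cup V(g)}g\}$. Give the vertices independent uniform labels in $[0,1]$, and let $U_p$ be the set of vertices with label at most $p$. Our aim is to show that $B_g(U_{1/2})$ is likely to contain most of the lines.

We will use the following set-up twice. Fix $p\in[1/8,1/2-\delta]$ and, for each line $g$, a family $\cD_g$ of subsets of $V$ which is closed under taking subsets (and may be empty). For $0\leq\tau\leq\delta/3$, put $U=U_{p+\tau}$ and $R=U_{p+\delta-\tau}$, so that $U\subseteq R$. Define
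\begin{gather*}
S(\ell)=\{g\in\cL:\ \ell\to_U g\text{ and }R\cup V(\ell)\in\cD_g\},\\
\phi(\ell)=\log(1+|S(\ell)|),\qquad
\psi_g(\ell)=\frac{\one_{g\in S(\ell)}}{1+|S(\ell)|},\qquad
\Phi(\tau)=\EE\sum_{\ell\in\cL}\phi(\ell).
\end{gather*}
For $h\colon\cL\to\mathbb R$, write $\|\nabla h\|=\sum_{q\in H}\max_{i,j}|h(\ell_i(q))-h(\ell_j(q))|$. The next lemma starts from a version of the Margulis--Russo formula (see \cite{Russo}). Its second part is the only place where we use the absence of hubs.

\begin{lemma}\label{lemma_influence}
We have $\EE\sum_g\|\nabla\psi_g\|\leq4\Phi'(\tau)$. In case (ii) we also have
\[
\EE\sum_g\|\nabla\psi_g\|\leq200\,d^{-0.1}\,\Phi'(\tau)+Ne^{-d^{0.99}}.
\]
\end{lemma}

\begin{proof}
Say that a vertex has \emph{state} $0$, $1$ or $2$ if it lies in $V\setminus R$, $R\setminus U$ or $U$, respectively. The states are independent, with probabilities $\pi_0=1-p-\delta+\tau$, $\pi_1=\delta-2\tau$ and $\pi_2=p+\tau$, each at least $\delta/3$. The set $S(\ell)$ does not depend on the states of the vertices in $V(\ell)$, and it can only grow when the state of a vertex is changed from $1$ to $0$ or to $2$.

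Let $\chi_v$ be $1/\pi_0$, $-2/\pi_1$ or $1/\pi_2$ according to whether $v$ has state $0$, $1$ or $2$. The $\chi_v$ are independent, have mean zero, and satisfy $|\chi_v|\leq6/\delta$. If $\phi^\sigma$ denotes the value of $\phi(\ell)$ when the state of $v$ is set to $\sigma$, then
\[
I(\ell,v):=\EE[\phi(\ell)\chi_v]=\EE[\phi^0+\phi^2-2\phi^1]\geq0.
\]
Differentiating the product measure gives $\Phi'(\tau)=\sum_{\ell}\sum_{v\in V}I(\ell,v)$. Hence
\[
J:=\sum_\ell\sum_{v\in L(\ell)}I(\ell,v)\leq\Phi'(\tau).
\]

Fix an edge $q=\{v_1,\dots,v_r\}$ with $v_i\in V_i$, and fix the states of all vertices outside $q$. Let $S_i^\sigma$ and $\phi_i^\sigma$ be the values of $S(\ell_i(q))$ and $\phi(\ell_i(q))$ when $v_i$ has state $\sigma$. For each $i$ we have
\[
S_i^1\subseteq S_i^0,\qquad S_i^1\subseteq S_i^2,\qquad S_{i+1}^1\subseteq S_i^2.
\]
The last inclusion follows from \eqref{eq_prepend}, since on both sides the condition involving $\cD_g$ is $R\cup q\in\cD_g$. These inclusions connect all $3r$ sets, and the increments of $\phi$ along them add up to
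\[
\sum_i(\phi_i^0-\phi_i^1)+2\sum_i(\phi_i^2-\phi_i^1)\leq2\sum_i(\phi_i^0+\phi_i^2-2\phi_i^1).
\]
Moreover, whenever $S\subseteq S'$ we have
\[
\sum_g\left|\frac{\one_{g\in S}}{1+|S|}-\frac{\one_{g\in S'}}{1+|S'|}\right|\leq2\,\frac{|S'|-|S|}{1+|S'|}\leq2\log\frac{1+|S'|}{1+|S|}.
\]
Using the triangle inequality, taking expectations and summing over $q$, we get
\begin{equation}\label{eq_gradient}
\EE\|\nabla\phi\|\leq2J\qquad\text{and}\qquad\EE\sum_g\|\nabla\psi_g\|\leq4J.
\end{equation}
This proves the first claim.

Now assume (ii), and let $k=\lceil d/24\rceil$. Every line has at least $d/12$ edges, and there are no hubs. So for each line $\ell$ and each $v\in L(\ell)$ we can choose $k$ edges $q\in\ell$, and for each of them a line $\ell'\neq\ell$ through $q$ at which $v$ is not popular. Summing over the chosen quadruples $(\ell,v,q,\ell')$,
\begin{equation}\label{eq_transfer}
kJ=\sum I(\ell',v)+\sum\EE\big[(\phi(\ell)-\phi(\ell'))\chi_v\big].
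\end{equation}
The pair $(q,v)$ determines $\ell$, so each pair $(\ell',v)$ occurs in fewer than $d^{0.9}$ quadruples. Hence the first sum is at most $d^{0.9}\Phi'(\tau)$.

In the second sum, group the terms according to $(q,\ell,\ell')$. There are at most six groups for each $q$, and each contributes $\EE[(\phi(\ell)-\phi(\ell'))W]$, where $W$ is the sum of $\chi_v$ over a fixed set of at most $2d$ vertices. By \eqref{eq_gradient}, the outcomes with $|W|\leq k/24$ contribute at most $6\cdot\frac{k}{24}\,\EE\|\nabla\phi\|\leq kJ/2$ in total. By Hoeffding's inequality, $\PP(|W|>k/24)\leq e^{-\Omega(\delta^2d)}$. Since $|H|\leq dN$, $0\leq\phi\leq2\Lambda$ and $|W|\leq12d/\delta$, the other outcomes contribute at most $Ne^{-d^{0.99}}$ in total. Thus \eqref{eq_transfer} gives $kJ/2\leq d^{0.9}\Phi'(\tau)+Ne^{-d^{0.99}}$, and the second claim follows from \eqref{eq_gradient}.
\end{proof}

To measure the size of $B_g(U)$, put $K=2\cdot8^{r-1}$ and
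\[
B_g^\circ(U)=\{\ell\in B_g(U):V(\ell)\subseteq U\cup V(g)\},\qquad m_g(U)=\min\{|B_g(U)|,\,K|B_g^\circ(U)|\}.
\]
The function $m_g$ is increasing, is always at least $1$, and does not depend on $U\cap V(g)$. We show next that increasing $p$ by $\delta$ is very likely to halve an upper bound on $\log(N/m_g(U_p))$.

\begin{lemma}\label{lemma_growth}
Let $g$ be a line, let $p\in[1/8,1/2-\delta]$ and let $u\geq1/2$. In case (i) assume that $C_r$ is sufficiently large, and in case (ii) assume that $u\leq2d^{0.95}$. Then
\[
\PP\big(m_g(U_p)\geq Ne^{-u}\text{ and }m_g(U_{p+\delta})<Ne^{-u/2}\big)\leq e^{-u}/100.
\]
\end{lemma}

\begin{proof}
Suppose not, and let $s=Ne^{-u/2}$. Use the set-up above with $\cD_g=\{T\subseteq V:m_g(T)<s\}$ and with all the other families empty. Writing $A=\{\ell:g\in S(\ell)\}$, we have $\Phi=(\log2)\,\EE|A|$ and $\|\nabla\psi_g\|=|\partial A|/2$.

The event $V(g)\subseteq U_p$ has probability at least $8^{1-r}$ and is independent of the event in the statement. If both occur and $\tau=0$, then $A\supseteq B_g^\circ(U_p)$, so $|A|\geq Ne^{-u}/K$. Hence $\Phi(0)\geq Ne^{-O(u)}$. As $\Phi$ is increasing and at most $N$, the mean value theorem applied to $\log\Phi$ gives some $\tau$ for which
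\begin{equation}\label{eq_slow}
\Phi'(\tau)=O(u/\delta)\,\EE|A|\qquad\text{and}\qquad\EE|A|\geq Ne^{-O(u)}.
\end{equation}

Fix this $\tau$, and let $A^\circ=\{\ell\in A:V(\ell)\subseteq R\}$. Whether $\ell\in A$ is independent of the labels on $V(\ell)$, so $\EE|A^\circ|\geq8^{1-r}\EE|A|=2\EE|A|/K$. On the other hand, if $|A|\geq s$ then $A$ is non-empty, so $m_g(R)<s\leq|A|\leq|B_g(R)|$. This forces $|A^\circ|\leq|B_g^\circ(R)|<s/K\leq|A|/K$. It follows that $\EE[\,|A|\one_{|A|<s}]\geq\EE|A|/K$, and \eqref{eq_expansion} yields
\begin{equation}\label{eq_boundary}
\EE|\partial A|\geq\frac{\rho u}{4K\Lambda}\,\EE|A|.
\end{equation}

In case (i), Lemma~\ref{lemma_influence} and \eqref{eq_slow} give $\EE|\partial A|=O(u/\delta)\,\EE|A|$. By \eqref{eq_boundary} we get $\rho=O(\Lambda\log\Lambda)$, a contradiction for large $C_r$. In case (ii), we have $Ne^{-d^{0.99}}\leq\EE|A|/d$ by \eqref{eq_slow} and the bound on $u$, so Lemma~\ref{lemma_influence} gives $\EE|\partial A|=O(d^{-0.1}u/\delta)\,\EE|A|$. By \eqref{eq_boundary} we get $d^{1.1}=O(\Lambda/\delta)=O(d\log^2d)$, which is again a contradiction.
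\end{proof}

In case (ii), Lemma~\ref{lemma_growth} applies only once $B_g$ is already fairly large. To get started we consider all the lines $g$ at once. It is here that the logarithm in the definition of $\phi$ matters.

\begin{lemma}\label{lemma_start}
In case (ii), more than half of the lines $g$ satisfy
\[
\PP\big(m_g(U_{1/8+\delta})<Ne^{-2d^{0.95}}\big)\leq1/10.
\]
\end{lemma}

\begin{proof}
Let $u=d^{0.95}$. Use the set-up with $p=1/8$ and $\cD_g=\{T\subseteq V:|B_g(T)|<Ne^{-u}\}$ for every $g$. Since $0\leq\Phi\leq2\Lambda N$, we can fix $\tau$ with $\Phi'(\tau)\leq6\Lambda N/\delta$.

If $\psi_g$ is not identically zero then $R\in\cD_g$, and $\psi_g$ is supported on $B_g(R)$. So for every $\theta\geq0$ the set $\{\ell:\psi_g(\ell)>\theta\}$ has fewer than $Ne^{-u}$ elements, and by \eqref{eq_expansion},
\[
\|\nabla\psi_g\|=\int_0^\infty\big|\partial\{\ell:\psi_g(\ell)>\theta\}\big|\,\mathrm{d}\theta\geq\frac{du}{24\Lambda}\sum_\ell\psi_g(\ell).
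\]
If $R\in\cD_\ell$ then also $R\cup V(\ell)\in\cD_\ell$, so $\ell\in S(\ell)$ and therefore $\sum_g\psi_g(\ell)\geq1/2$. Summing the last display over $g$ and applying Lemma~\ref{lemma_influence}, we get
\[
\sum_\ell\PP(R\in\cD_\ell)\leq\frac{48\Lambda}{du}\cdot O\!\left(\frac{d^{-0.1}\Lambda N}{\delta}\right)=O(d^{-0.05}\log^3d)\,N=o(N).
\]
As $R\subseteq U_{1/8+\delta}$, more than half of the lines $g$ satisfy $\PP(|B_g(U_{1/8+\delta})|<Ne^{-u})\leq1/10$.

Finally, let $T\subseteq V$ and $\ell\in B_g(T)$. Following the corresponding path for two steps, or until it ends, takes us from $\ell$ to a line in $B_g^\circ(T)$. Each line is reached in this way from at most $1+2d+4d^2\leq e^u$ lines. So $m_g(T)\geq e^{-u}|B_g(T)|$, and the result follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma_cycle}]
Start with $p=1/8+\delta$, and with $u=\Lambda$ in case (i) and $u=2d^{0.95}\leq\Lambda$ in case (ii). Then more than half of the lines $g$ satisfy $\PP(m_g(U_p)<Ne^{-u})\leq1/10$. This is trivial in case (i), and is Lemma~\ref{lemma_start} in case (ii). For such a line, apply Lemma~\ref{lemma_growth} repeatedly, each time replacing $(p,u)$ by $(p+\delta,u/2)$, until $u<1/2$. This takes at most $2\log\Lambda$ rounds, so $p$ stays below $1/2$, and the error probabilities $e^{-u}/100$ add up to less than $1/50$. Since $e^{-1/2}>0.6$, we conclude that more than half of the lines $g$ satisfy
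\[
\PP\big(|B_g(U_{1/2})|\geq0.6N\big)>1/2.
\]

Let $F_g(U)$ be the set of lines $\ell$ for which there is a path from $g$ to $\ell$ whose vertices outside $V(g)\cup V(\ell)$ lie in $U$. Reversing the cyclic order of the vertex classes reverses all paths and preserves our hypotheses, so the same conclusion holds for $F_g$. Moreover, $V\setminus U_{1/2}$ has the same distribution as $U_{1/2}$. Hence there are a line $g$ and a set $U$ such that $B_g(U)$ and $F_g(V\setminus U)$ both have size at least $0.6N$. As $N\geq\rho$ is large, they have a common element $\ell\neq g$. So we have a path from $\ell$ to $g$ and a path from $g$ to $\ell$ with no common vertex outside $V(\ell)\cup V(g)$.

Both paths have at least $r-1$ steps. Indeed, if the path from $g$ to $\ell$, say, were shorter, then the last vertex of $V(g)$ would lie in $V(\ell)$. But this vertex is appended in the final step of the path from $\ell$ to $g$, so it is not in $V(\ell)$. Thus $V(\ell)$ and $V(g)$ are disjoint, and gluing the two tight paths along these sets gives a tight cycle on at least $2r-2>r$ vertices.
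\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_general}]
Let $\rho=C_r\Lambda\log\Lambda$, and consider an $r$-uniform hypergraph on $n$ vertices with at least $2\rho n^{r-1}r^r/r!$ edges. A random partition of the vertices gives an $r$-partite subhypergraph with at least $2\rho n^{r-1}$ edges. Make this into a system by taking the $i$-lines to be the maximal sets of edges agreeing outside $V_i$. There are at most $n^{r-1}$ lines, so by Lemma~\ref{lemma_expander} some subsystem is a $\rho$-expander. It contains a tight cycle by Lemma~\ref{lemma_cycle}(i). The last assertion of the theorem now follows from \eqref{eq_lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_three}]
By \eqref{eq_lower}, it is enough to find a tight cycle in any $3$-uniform hypergraph on $n$ vertices with at least $3dn^2$ edges. Pass to a $3$-partite subhypergraph with at least $2dn^2/3$ edges. While some pair of vertices lies in at least one but fewer than $d$ edges, delete all the edges containing it. At most $dn^2/2$ edges are deleted, so a non-empty set $H$ remains. Make $H$ into a system by splitting the edges through each covered pair into lines, each with between $d$ and $2d$ edges. There are at most $3|H|/d\leq n^3$ lines.

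If at least half of the edges are hubs, then we are done by Lemma~\ref{lemma_hubs}. Otherwise, the edges which are not hubs form a subsystem with at least $d/6$ times as many edges as lines. By Lemma~\ref{lemma_expander}, it has a subsystem which is a $(d/12)$-expander. This expander has no hubs, and each of its lines has at most $2d$ edges. So it contains a tight cycle by Lemma~\ref{lemma_cycle}(ii).
\end{proof}

\begin{thebibliography}{9}

\bibitem{ABSZZ}
N.~Alon, M.~Buci\'c, L.~Sauermann, D.~Zakharov and O.~Zamir.
Essentially tight bounds for rainbow cycles in proper edge-colourings.
arXiv:2309.04460, 2023.

\bibitem{HuangMa}
H.~Huang and J.~Ma.
On tight cycles in hypergraphs.
\emph{SIAM J. Discrete Math.}, 33:230--237, 2019.

\bibitem{Janzer}
B.~Janzer.
Large hypergraphs without tight cycles.
arXiv:2012.07726, 2020.

\bibitem{KS}
J.~Koml\'os and E.~Szemer\'edi.
Topological cliques in graphs.
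\emph{Combin. Probab. Comput.}, 3:247--256, 1994.

\bibitem{Letzter}
S.~Letzter.
Hypergraphs with no tight cycles.
arXiv:2106.12082, 2021.

\bibitem{MPS}
D.~Mubayi, O.~Pikhurko and B.~Sudakov.
Hypergraph Tur\'an problem: some open questions.
AIM workshop problem list, 2011.

\bibitem{Russo}
L.~Russo.
On the critical percolation probabilities.
\emph{Z. Wahrsch. Verw. Gebiete}, 56:229--237, 1981.

\bibitem{SudakovTomon}
B.~Sudakov and I.~Tomon.
The extremal number of tight cycles.
arXiv:2009.00528, 2020.

\bibitem{Verstraete}
J.~Verstra\"ete.
Extremal problems for cycles in graphs.
In \emph{Recent Trends in Combinatorics}, pages 83--116. Springer, 2016.

\end{thebibliography}

\end{document}
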